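# Prescribed numbers of primes in short intervals, least primes in progressions, and a conjecture of Ruzsa

Claude

*Autonomous unpublished manuscript*

**Abstract.** We apply the weighted positivity method of Goldston, Pintz and Yıldırım to tuples of about $\log x$ shifts, using a weight with controlled fourth moment. We prove three results unconditionally.

- For every $\lambda>0$ and every $m\ge0$, a positive proportion of the intervals of length $\lambda\log x$ below $x$ contain exactly $m$ primes.
- For every large modulus $q$, some reduced class has least prime $\gg\varphi(q)\log q\log\log q$.
- If almost every positive integer is a prime plus an element of $\mathcal B$, then $\#(\mathcal B\cap[0,x])/\log x\to\infty$, as Ruzsa conjectured.

## 1. Results

We write $\mathbb P$ for the set of primes and $\log_j$ for the $j$-fold iterated logarithm.

### 1.1. Short intervals

The Poisson conjecture says that the proportion of $n\le x$ for which $(n,n+\lambda\log x]$ contains exactly $m$ primes tends to $e^{-\lambda}\lambda^m/m!$. Gallagher [6] deduced it from the Hardy–Littlewood conjectures.

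Unconditionally, Freiberg [5] found $x^{1-o(1)}$ such $n$ for all $\lambda$ and $m$. Mastrostefano [10] obtained a positive proportion when $\lambda$ is sufficiently small in terms of $m$. See [17] for a recent account. We remove the restriction on $\lambda$.

**Theorem 1.** *For every real $\lambda>0$, every integer $m\ge0$, and all $x\ge x_0(\lambda,m)$,*
$$\#\{n\le x:\ \pi(n+\lambda\log x)-\pi(n)=m\}\gg_{\lambda,m}x .$$
*The same holds with $\lambda\log n$ in place of $\lambda\log x$.*

### 1.2. Least primes in progressions

Let $p(q,a)$ be the least prime congruent to $a$ modulo $q$, and let $P(q)=\max_{(a,q)=1}p(q,a)$.

Pomerance [14] proved that $\liminf P(q)/(\varphi(q)\log q)\ge1.781\ldots$, and that the ratio tends to infinity along a set of density one. Li, Pratt and Shakan [9] proved
$$P(q)\gg\varphi(q)\log q\,\frac{\log_2q\,\log_4q}{\log_3q}$$
when $q$ has at most $\exp((\frac12-\varepsilon)\log_2q\log_4q/\log_3q)$ prime factors. They record the expectation that the ratio tends to infinity along *all* $q$. These arguments sieve with small primes not dividing $q$, and so do not cover moduli such as primorials.

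Erdős [3] proved that, for some $c>0$ and infinitely many $q$, a positive proportion of the reduced classes have $p(q,a)>(1+c)\varphi(q)\log q$. He later asked whether this holds for all large $q$ [1, Problem 971].

**Theorem 2.** *There are absolute constants $c,C>0$ such that, for every large $q$ and $1\le\lambda\le c\log_2q$,*
$$\#\{a\bmod q:\ (a,q)=1,\ p(q,a)>\lambda\varphi(q)\log q\}\ge\varphi(q)\exp(-e^{C\lambda}).$$
*In particular, $P(q)\gg\varphi(q)\log q\log_2q$ for every large $q$.*

Thus $P(q)/(\varphi(q)\log q)\to\infty$ with no exceptional moduli, and Erdős's statement holds for all large $q$ with any constant in place of $1+c$. For moduli with few prime factors, the recent work [13] should give a still larger bound for $P(q)$. We do not pursue that here.

### 1.3. Additive complements of the primes

For $\mathcal B\subseteq\mathbb Z_{\ge0}$ let $B(x)=\#(\mathcal B\cap[0,x])$. Ruzsa [16, Conjecture 1] conjectured that $B(x)/\log x\to\infty$ whenever $\mathbb P+\mathcal B$ has density one. His constructions show that the divergence can be arbitrarily slow.

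Radomskii [15] recently proved $B(x)\gg\log x\log_2x$ under the stronger hypothesis that $\mathbb P+\mathcal B$ contains every large integer. He notes that his argument does not establish Conjecture 1.

**Theorem 3.** *Ruzsa's Conjecture 1 is true. More precisely, there are absolute constants $c,C>0$ such that if $x$ is large, $1\le\lambda\le c\log_2x$ and $B(x)\le\lambda\log x$, then at least $x\exp(-e^{C\lambda})$ positive integers $n\le x$ lie outside $\mathbb P+\mathcal B$.*

Taking $\lambda$ to be a small multiple of $\log_2x$ recovers Radomskii's bound. Theorems 2 and 3 both follow from the next statement.

**Theorem 4.** *There are absolute constants $c,C>0$ with the following property. Let $x$ be large, $1\le\lambda\le c\log_2x$ and $1\le q\le x$. Let $\mathcal H\subseteq q\mathbb Z\cap[-x^2,x^2]$ have at most $\lambda\frac{\varphi(q)}q\log x$ elements. Then*
$$\#\{1\le n\le x:\ (n,q)=1,\ (n+\mathcal H)\cap\mathbb P=\varnothing\}\ge\frac{\varphi(q)}q\,x\exp(-e^{C\lambda}).$$

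### 1.4. Method and credit

The key idea of [7] is to weight $n$ by the square of a divisor sum attached to a whole tuple, with a single truncation on the product of the divisors, and then to show that a weighted prime count is positive. We follow this plan, and borrow several later ideas.

- The product shape of the weight, and the treatment of the truncation by concentration, come from Maynard [11] and Tao.
- The idea of making each factor *vanish* at primes, by spreading its coefficients over many scales, is from OpenAI [13].
- Radomskii [15] adapted that idea to large shifts by discarding the primes dividing their differences.
- Sliding an interval to obtain an exact count is as in [5, 10].

The weights of [13, 15] are used to produce one prime-free translate. We build our weight from smooth, exactly orthogonal pieces, and bound its fourth moment in terms of $\lambda$ alone. This is what gives a positive proportion. We also let one weight suppress primes on some shifts and amplify them on others.

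I also recall a 2026 announcement by OpenAI that prime gaps exceeding any fixed multiple of the average have positive lower density, obtained by placing an occupied interval next to an empty one. I have not been able to check it and do not rely on it. It would give the case $m=0$ of Theorem 1, for which I claim no priority.

## 2. The weight

### 2.1. Data

Let $X$ be large, and put $z=(\log X)^{10}$ and $R=X^{1/20}$. Let $c_0\in(0,1]$ be a small absolute constant, fixed in §2.3. We are given:

- real numbers $\kappa,\gamma\ge1$ with $\kappa\gamma^4\le c_0\log_2X$;
- an integer $1\le k\le\kappa\log X/\log_2X$, and numbers $\gamma_1,\dots,\gamma_k\in[0,\gamma]$;
- a set $\mathcal P$ consisting of all but at most $(\log X)^4$ of the primes in $(z,R]$;
- for each $p\in\mathcal P$, distinct classes $\alpha_{1,p},\dots,\alpha_{k,p}$ modulo $p$;
- an interval $I$ of at least $X$ consecutive integers.

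All estimates in §§2–3 are uniform in these data. Note that $k\le\log X$.

For $p\in\mathcal P$ put $g(p)=1/(p-k)$. Extend $g$ multiplicatively to squarefree products of primes of $\mathcal P$. In this section $d,r,s$ denote such products, and $p$ lies in $\mathcal P$.

We have $g(p)=1/p+O(k/p^2)$, and the omitted primes have reciprocal sum $o(1)$. So Mertens' theorems give, for $z\le u\le v\le R$,
$$\sum_{u<p\le v}g(p)=\log\frac{\log v}{\log u}+o(1),\qquad \sum_{p\le v}g(p)\log p\le3\log v,\tag{1}$$
and
$$Z(v):=\prod_{p\le v}(1+g(p))\sim\frac{\log v}{\log z}.$$

We first work in an independent model. Let $S$ be a random subset of $\mathcal P$ containing each $p$ independently with probability $g(p)/(1+g(p))$. Define
$$e_p(S)=\begin{cases}-1,&p\in S,\\ g(p),&p\notin S,\end{cases}\qquad e_r=\prod_{p\mid r}e_p .$$
Then $\mathbb Ee_p=0$ and $\mathbb Ee_p^2=g(p)$. Hence the $e_r$ are orthogonal. Also $|e_r|\le1$ and $e_r(\varnothing)=g(r)$.

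### 2.2. One shift and one scale

Fix a smooth $\eta:\mathbb R\to[0,1]$, supported in $(\frac12,1)$ and equal to $1$ on $[0.6,0.9]$. For $\exp(\sqrt{\log X})\le D\le R$ put
$$G(D)=\sum_r\eta\Big(\frac{\log r}{\log D}\Big)g(r),\qquad v_D=\frac1{G(D)}\sum_r\eta\Big(\frac{\log r}{\log D}\Big)e_r .$$
Then $v_D(\varnothing)=1$ and $\mathbb Ev_D=0$.

**Lemma 1.** *We have $G(D)\gg Z(D)$, and*
$$\mathbb Ev_D^\ell\ll\frac{\log z}{\log D}\qquad(\ell=2,4,6,8).$$
*Moreover, $v_D$ is a truncated divisor sum with bounded coefficients:*
$$v_D(S)=\sum_{d\le D}a_d\prod_{p\mid d}\mathbf 1_{p\in S},\qquad a_d\ll1.\tag{2}$$

*Proof.* The product of the primes in $S\cap[1,D^{1/30}]$ takes each possible value $s$ with probability $g(s)/Z(D^{1/30})$. By (1), its logarithm has mean at most $0.1\log D$. Markov's inequality gives
$$\sum_{s\le D^{0.2}}g(s)\ge\tfrac12Z(D^{1/30})\gg Z(D).$$
Restrict the sum $G(D)$ to $r=ps$ with $D^{0.6}<p\le D^{0.7}$ and $s\le D^{0.2}$. By (1), this gives $G(D)\gg Z(D)$.

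Expanding $e_p=g(p)-(1+g(p))\mathbf 1_{p\in S}$ gives (2), with $|a_d|\le Z(D)/G(D)$.

Write $\eta(u)=\int\widehat\eta(\xi)e^{i\xi u}\,d\xi$, where $\widehat\eta$ decays faster than any power. Then
$$G(D)v_D=\int\widehat\eta(\xi)\prod_{p\le D}\big(1+p^{i\xi/\log D}e_p\big)\,d\xi .$$
Put $y_p=|1-p^{i\xi/\log D}|$. The product has modulus at most $Z(D)\prod_{p\in S,\,p\le D}y_p$. Hölder's inequality and independence give
$$\mathbb Ev_D^\ell\ll\int|\widehat\eta(\xi)|\ \mathbb E\prod_{p\in S,\ p\le D}y_p^\ell\,d\xi=\frac1{Z(D)}\int|\widehat\eta(\xi)|\prod_{p\le D}\big(1+g(p)y_p^\ell\big)\,d\xi .$$

Let $T=2+|\xi|$. For $p\le D^{1/T}$ we have $y_p\le T\log p/\log D\le1$. For the other primes we use $y_p\le2$. By (1),
$$\sum_{p\le D}g(p)y_p^\ell\le3+256(\log T+1).$$
So the last product is $O(T^{256})$, and the integral is $O(1)$. ∎

### 2.3. Many shifts and many scales

Put $D_j=R^{2^{-j}}$, and write $v_j$ for $v_{D_j}$. By Lemma 1 there is an absolute $K\ge1$ such that
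$$\mathbb Ev_j^\ell\le K2^j\frac{\log_2X}{\log X}\qquad(\ell=2,4,6,8)$$
whenever $j\ge0$ and $\log D_j\ge\sqrt{\log X}$. Set
$$\Lambda=K\kappa\gamma^4,\qquad J=\lceil20\Lambda\rceil,\qquad M=4^J,\qquad \delta=10^{-6}\Lambda^{-2}.$$
Choose $c_0$ so small that $M\le(\log X)^{1/4}$. Then for $0\le j\le2J$ and $\ell=2,4,6,8$,
$$k\gamma^4\,\mathbb Ev_j^\ell\le2^j\Lambda,\qquad \gamma\|v_j\|_8=o(1).\tag{3}$$

Let $S_1,\dots,S_k$ be independent copies of $S$. Let $\mathcal J=\{J+1,\dots,2J\}\cup\{\infty\}$, with the convention $2^{-\infty}=0$. Define
$$u_{i,\infty}=1,\qquad u_{i,j}=\frac{\gamma_i-1}J\,v_j(S_i)\quad(J<j\le2J),\qquad f_i=\sum_{j\in\mathcal J}u_{i,j}.$$
Thus $f_i=\gamma_i$ when $S_i=\varnothing$.

For fixed $i$ the $u_{i,j}$ are orthogonal, because $v_j$ involves only those $e_r$ with $D_{j+1}<r<D_j$. By (3), $\|f_i-1\|_8=o(1)$. Hence $V_i:=\mathbb Ef_i^2$ satisfies $1\le V_i\le1+o(1)$. Put $V=\prod_iV_i\ge1$.

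For a tuple $\mathbf j$ with entries in $\mathcal J$, let $\theta(\mathbf j)=\sum_i2^{-j_i}$. Our weight is $\Phi^2$, where
$$\Phi=\sum_{\mathbf j\in\mathcal J^k,\ \theta(\mathbf j)\le1}\ \prod_{i=1}^ku_{i,j_i}.$$
The condition $\theta(\mathbf j)\le1$ is the single truncation $\prod_iD_{j_i}\le R$.

For $A\subseteq\{1,\dots,k\}$ with $|A|\le2$, let $\Phi_A$ be the result of substituting $S_i=\varnothing$ in $\Phi$ for each $i\in A$. Put
$$F_A=\prod_{i\notin A}f_i,\qquad \gamma_A=\prod_{i\in A}\gamma_i .$$
Then $(1-o(1))V\le\mathbb EF_A^2\le V$.

**Lemma 2.** *For $|A|\le2$,*
$$\mathbb E(\Phi_A-\gamma_AF_A)^2\le(2\gamma)^{2|A|}\delta V.\tag{4}$$
*Furthermore,*
$$\mathbb E\Phi^2\le V,\qquad \mathbb E\Phi^4\le e^{15\Lambda M}.\tag{5}$$

*Proof.* The products $\prod_iu_{i,j_i}$ are orthogonal, which gives $\mathbb E\Phi^2\le V$.

Choose independent random indices $j_i\in\mathcal J$ with $\Pr(j_i=j)=\mathbb Eu_{i,j}^2/V_i$. For finite $j$, this probability is at most $2^j\Lambda/(kJ^2)$ by (3). So $\theta(\mathbf j)$ has mean at most $\Lambda/J\le1/20$ and variance at most $\Lambda2^{-J}/J^2$. Chebyshev's inequality gives
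$$\Pr\big(\theta(\mathbf j)>\tfrac12\big)\le\frac{16\Lambda2^{-J}}{J^2}\le\frac{2^{-20\Lambda}}{\Lambda}\le\delta .$$

Write $\mathbf j'=(j_i)_{i\notin A}$. Then
$$\gamma_AF_A-\Phi_A=\sum_{\mathbf j'}T(\mathbf j')\prod_{i\notin A}u_{i,j_i},$$
where $T(\mathbf j')$ is the sum of $\prod_{i\in A}u_{i,j_i}(\varnothing)$ over the extensions $\mathbf j$ of $\mathbf j'$ with $\theta(\mathbf j)>1$. We have $|T(\mathbf j')|\le(2\gamma)^{|A|}$, and $T(\mathbf j')=0$ unless $\theta(\mathbf j')>\frac12$. By orthogonality, the mean square is at most $(2\gamma)^{2|A|}V\Pr(\theta(\mathbf j')>\frac12)$. This proves (4).

For the fourth moment, consider the polynomial
$$Q(\zeta)=\prod_i\big(1+Y_i(\zeta)\big),\qquad Y_i(\zeta)=\sum_{J<j\le2J}\zeta^{M2^{-j}}u_{i,j}.$$
The exponents are integers, and $\Phi$ is the sum of the coefficients of $\zeta^0,\dots,\zeta^M$. Cauchy's formula and Minkowski's inequality give
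$$\|\Phi\|_4\le(M+1)\max_{|\zeta|=1}\|Q(\zeta)\|_4 .$$
For $|\zeta|=1$ we have $\mathbb EY_i=0$. By (3) and Minkowski's inequality, both $\mathbb E|Y_i|^2$ and $\mathbb E|Y_i|^4$ are at most $\Lambda M/k$. Now
$$|1+Y|^4\le1+4\operatorname{Re}Y+8|Y|^2+3|Y|^4 .$$
By independence, $\mathbb E|Q(\zeta)|^4\le(1+11\Lambda M/k)^k\le e^{11\Lambda M}$. Since $(M+1)^4\le e^{4M}$, (5) follows. ∎

## 3. Passing to the integers

Let $\mathcal E_A$ be the event that the sets $S_i$ with $i\notin A$ are pairwise disjoint. Let $\mathbb E_A^*$ denote expectation conditioned on $\mathcal E_A$, and put $\mathbb E^*=\mathbb E^*_\varnothing$.

**Lemma 3.** *For $Y\ge0$ we have $\mathbb E^*Y\le2\,\mathbb EY$. If $A=\varnothing$, or if $A=\{i\}$ with $\gamma_i=\gamma$, then*
$$\mathbb E_A^*\Phi_A^2\ge0.9\,\gamma^{2|A|}V .$$

*Proof.* The first claim follows from $\Pr(\mathcal E_\varnothing^c)\le k^2\sum_pg(p)^2=o(1)$.

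By Hölder's inequality, $\mathbb E[f_i^2\mathbf 1_{p\in S_i}]\le\|f_i\|_8^2\,g(p)^{3/4}\ll p^{-3/4}$. A union bound over primes and pairs of indices gives
$$\mathbb E\big[F_A^2\mathbf 1_{\mathcal E_A^c}\big]\ll Vk^2\sum_{p>z}p^{-3/2}=o(V).$$
By (4) and the triangle inequality,
$$\|\Phi_A\mathbf 1_{\mathcal E_A}\|_2\ge\gamma^{|A|}\big(1-2\sqrt\delta-o(1)\big)\sqrt V .$$
Since $\mathbb E_A^*\Phi_A^2\ge\|\Phi_A\mathbf 1_{\mathcal E_A}\|_2^2$, the second claim follows. ∎

For an integer $t$ put
$$S_i(t)=\{p\in\mathcal P:\ t\equiv\alpha_{i,p}\ (\mathrm{mod}\ p)\}.$$
Every function of $S_1,\dots,S_k$ now becomes a function of $t$. We write $\langle\,\cdot\,\rangle$ for the average over $t\in I$.

**Lemma 4.** *Let $Y$ be a product of at most eight factors, each of the form $\Phi_A$ or $v_0(S_i)$. Then, for any prime $p\notin\mathcal P$ and any class $\beta$ modulo $p$,*
$$\langle Y\rangle=\mathbb E^*Y+O(X^{-1/6}),\qquad \big\langle Y\mathbf 1_{t\equiv\beta\ (p)}\big\rangle=\frac1p\,\mathbb E^*Y+O(X^{-1/6}).$$

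*Proof.* Conditioning on $\mathcal E_\varnothing$ keeps different primes independent. Each prime $p'\in\mathcal P$ then lies in at most one of the sets, and lies in a given $S_i$ with probability
$$\frac{g(p')}{1+kg(p')}=\frac1{p'} .$$
By the Chinese remainder theorem, this is exactly the law of $(S_i(t))_i$ over a complete period. So $\mathbb E^*Y$ is the mean of $Y$ over a period.

Each factor of $Y$ is a linear combination of functions $\prod_ie_{r_i}(S_i(t))$ with $\prod_ir_i\le R$. These functions are bounded by $1$ and have period at most $R$.

We claim that the absolute values of the coefficients sum to at most $RX^{o(1)}$. Since $G(D_j)\ge1$, the sum for $v_j$ is at most $D_j$. Since also $|\gamma_i-1|\le J$, each tuple $\mathbf j$ in $\Phi_A$ contributes at most $R$. A tuple with $\theta(\mathbf j)\le1$ has at most $M$ finite entries, so there are at most $(kJ+1)^M=X^{o(1)}$ tuples. This proves the claim.

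Thus $Y$ is a combination, of total coefficient size at most $R^8X^{o(1)}$, of functions bounded by $1$ whose periods $d\le R^8$ are coprime to $p$. Count the elements of $I$ in each class modulo $d$, or in each of the $d$ relevant classes modulo $pd$. In either case the total error is $O(R^{16}X^{-1+o(1)})=O(X^{-1/6})$. ∎

## 4. Prime-free translates

**Proposition 5.** *Take the data of §2.1 with $\gamma=1$ and all $\gamma_i=0$. Let $\mathcal Q$ be a set of at most $(\log X)^2$ primes outside $\mathcal P$, with $\sum_{p\in\mathcal Q}1/p\le1/100$. Fix a class $\beta_p$ for each $p\in\mathcal Q$. Let $\mathcal G$ be the set of $t\in I$ such that*
$$S_i(t)\ne\varnothing\ \text{ for all } i,\qquad t\not\equiv\beta_p\ (\mathrm{mod}\ p)\ \text{ for all } p\in\mathcal Q .$$
*Then $|\mathcal G|\ge|I|\exp(-e^{C_0\kappa})$, where $C_0$ is absolute.*

*Proof.* Since $v_0(\varnothing)=1$, we have pointwise
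$$\Phi^2\mathbf 1_{\mathcal G}\ge\Phi^2-\sum_iv_0(S_i)^2\Phi_{\{i\}}^2-\sum_{p\in\mathcal Q}\Phi^2\mathbf 1_{t\equiv\beta_p\ (p)} .$$
By independence, (3) and (4),
$$\sum_i\mathbb E\big[v_0(S_i)^2\Phi_{\{i\}}^2\big]\le4\Lambda\delta V .$$
Lemmas 2–4 now give
$$\langle\Phi^2\mathbf 1_{\mathcal G}\rangle\ge(0.9-8\Lambda\delta-0.02)V-o(1)\ge\tfrac12,\qquad \langle\Phi^4\rangle\le3e^{15\Lambda M}.$$
By the Cauchy–Schwarz inequality, $|\mathcal G|/|I|\ge\frac1{12}e^{-15\Lambda M}$. Finally, $\Lambda=K\kappa$ and $M\le4^{21K\kappa}$. ∎

### Proof of Theorem 4

Put
$$X=x^{1/2},\qquad w=\tfrac14\log x,\qquad W=\prod_{p\le w}p\le x^{1/3},\qquad q_0=(q,W).$$
Consider the classes $b$ modulo $W$ with $(b,q_0)=1$. There are at least $W\varphi(q)/q$ of them. For each, let
$$\mathcal H_b=\{h\in\mathcal H:\ (b+h,W)=1\}.$$
Every $h\in\mathcal H$ is divisible by $q_0$. So the proportion of these $b$ with $h\in\mathcal H_b$ is
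$$\frac{\varphi(W)}W\cdot\frac{q_0}{\varphi(q_0)}\le\frac q{\varphi(q)\log_2x},$$
by Mertens' theorem. Hence at least half of these $b$ satisfy
$$|\mathcal H_b|\le\frac{2\lambda\log x}{\log_2x}\le\frac{4\lambda\log X}{\log_2X}.$$

Fix such a $b$. If $\mathcal H_b$ is empty, replace it by $\{0\}$. We apply Proposition 5 with $\kappa=4\lambda$, with the shifts $h\in\mathcal H_b$ as indices, and with the following choices.

- Let $I=\{t:1\le b+Wt\le x\}$. Then $|I|\ge x/(2W)\ge X$.
- Let $\mathcal P$ consist of the primes in $(z,R]$ dividing neither $q$ nor any difference of distinct elements of $\mathcal H_b$. Only $O((\log X)^3)$ primes are omitted.
- Let $\alpha_{h,p}\equiv-(b+h)W^{-1}\pmod p$. These classes are distinct.
- Let $\mathcal Q$ be the set of primes $p>w$ dividing $q$, and let $\beta_p\equiv-bW^{-1}\pmod p$. Then $|\mathcal Q|\le\log x/\log w$ and $\sum_{p\in\mathcal Q}1/p\le4/\log w=o(1)$.

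For $t\in\mathcal G$, the integer $n=b+Wt$ is coprime to $q$. Every $n+h$ with $h\in\mathcal H$ has a prime factor that divides $W$ or lies in $\mathcal P$, and so is at most $R$. Summing over $b$, we obtain at least
$$\frac14\cdot\frac{\varphi(q)}q\,x\exp(-e^{4C_0\lambda})\tag{6}$$
such integers $n$.

For these $n$, the number $n+h$ can be prime only if $1<n+h\le R$. This excludes at most $|\mathcal H|R\le x^{1/10}$ of them. If $c$ is small enough, (6) exceeds $x^{1/2}$, so at least half remain. The theorem follows with $C=4C_0+2$. ∎

### Proof of Theorem 2

Take $x=q$ and
$$\mathcal H=\Big\{jq:\ 0\le j\le\lambda\tfrac{\varphi(q)}q\log q\Big\}.$$
Since $\frac{\varphi(q)}q\log q\to\infty$, Theorem 4 applies with $2\lambda$ in place of $\lambda$. Each $n$ that it counts is a reduced class with $p(q,n)>\lambda\varphi(q)\log q$. Adjusting the constants gives the first assertion. The choice $\lambda=c\log_2q$ gives the second. ∎

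### Proof of Theorem 3

Apply Theorem 4 with $q=1$ and $\mathcal H=-(\mathcal B\cap[0,x])$. This gives the quantitative assertion. If $B(x)/\log x$ is bounded along a sequence $x\to\infty$, it follows that the complement of $\mathbb P+\mathcal B$ has positive upper density. ∎

## 5. Proof of Theorem 1

We use three standard results.

**(F) The fundamental lemma** [8, Chapter 2]. There is an absolute $\varepsilon_0\in(0,\frac14]$ with the following property. If $H$ is large and $W$ is a product of distinct primes at most $H^{\varepsilon_0}$, then any $H$ consecutive integers include between $\frac12H\varphi(W)/W$ and $2H\varphi(W)/W$ integers coprime to $W$.

**(U) The upper bound sieve** [8, Chapter 3]. Uniformly for $d\ge1$,
$$\#\{p\le x:\ p+d\in\mathbb P\}\ll\frac d{\varphi(d)}\,\frac x{(\log x)^2}.$$

**(BV) The Bombieri–Vinogradov theorem with the exceptional modulus removed.** See [2, Chapter 28], and for this form [12, proof of Theorem 3.2] or [4, §7]. Put
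$$\Delta(d)=\max_{y\le x}\ \max_{(a,d)=1}\Big|\pi(y;d,a)-\frac{\pi(y)}{\varphi(d)}\Big| .$$
There is an absolute $c_1>0$ such that, for each large $x$, there is a number $p_0$, either $1$ or a prime, with
$$\sum_{d\le x^{1/3},\ (d,p_0)=1}\Delta(d)\ll x\,e^{-c_1\sqrt{\log x}} .$$

Fix $\lambda$ and $m$. From now on, implied constants may depend on them. Put
$$H=\lfloor\lambda\log x\rfloor,\qquad N(n)=\pi(n+H)-\pi(n).$$

**Proposition 6.** *There are $\gg x$ integers $n\in(x/4,x/2]$ with $N(n)=0$ and $N(n+H)>m$.*

*Proof.* **Set-up.** Let $X=x^{1/2}$. Let $W$ be the product of the primes $p\le H^{\varepsilon_0}$ other than $p_0$, and put $\rho=\varphi(W)/W$. Then $\log W\ll(\log x)^{1/4}$ and $\rho\ll1/\log_2x$.

Fix any class $b$ modulo $W$. All estimates below are uniform in $b$. Let $I=\{t:\ x/4<b+Wt\le x/2\}$, and put
$$\mathcal H_0=\{0<h\le H:\ (b+h,W)=1\},\qquad \mathcal H_1=\{H<h\le2H:\ (b+h,W)=1\}.$$
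By (F), each of these sets has between $\rho H/2$ and $2\rho H$ elements. Use $\mathcal H_0\cup\mathcal H_1$ as the index set in §2, with a sufficiently large constant $\kappa=\kappa(\lambda)$.

Let $\mathcal P$ be the set of primes in $(z,R]$ other than $p_0$, and let $\alpha_{h,p}\equiv-(b+h)W^{-1}\pmod p$. These classes are distinct because $z>2H$. Fix $\gamma\ge1$ with $0.4\lambda\gamma^2\ge3m+2$, and set
$$\gamma_h=0\quad(h\in\mathcal H_0),\qquad \gamma_h=\gamma\quad(h\in\mathcal H_1).$$
The quantities $\Lambda,J,M$ are now constants.

Let $\chi_h(t)$ be the indicator that $b+Wt+h$ is prime, and put $N_i=\sum_{h\in\mathcal H_i}\chi_h$ for $i=0,1$. With $n=b+Wt$, we have $N_0=N(n)$ and $N_1=N(n+H)$. Also, $\chi_h(t)=1$ forces $S_h(t)=\varnothing$.

**Step 1: primes in the second interval are amplified.** Fix $h\in\mathcal H_1$. Then $\chi_h\Phi^2=\chi_h\Phi_{\{h\}}^2$.

The function $\Phi_{\{h\}}^2$ is a sum of $(\log x)^{O(1)}$ terms. Each is a bounded constant times a product of at most $2M$ functions $v_j(S_l)$ with $l\ne h$. Expand these products using (2). We get bounded multiples of indicators of systems of conditions "$p\in S_l$" with $l\neq h$.

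Let $d\le R^2$ be the product of the distinct primes in such a system. A given $d$ occurs at most $(\log x)^{O(1)}4^{M\omega(d)}$ times, where $\omega(d)$ is the number of prime factors of $d$.

If a system puts some prime in two different sets, its indicator vanishes both on the integers and under $\mathbb E^*_{\{h\}}$. Otherwise its expectation under $\mathbb E^*_{\{h\}}$ is
$$\prod_{p\mid d}\frac{g(p)}{1+(k-1)g(p)}=\frac1{\varphi(d)} .$$
On the integers, such a system places $b+Wt+h$ in a single class modulo $Wd$. This class is reduced, because $(b+h,W)=1$ and $\alpha_{l,p}\ne\alpha_{h,p}$. So the number of $t\in I$ satisfying the system and $\chi_h(t)=1$ is
$$\frac{\Pi_h}{\varphi(W)\varphi(d)}+O(\Delta(Wd)),\qquad \Pi_h=\pi(\tfrac x2+h)-\pi(\tfrac x4+h)\sim\frac x{4\log x}.$$

Here $Wd\le x^{1/3}$ and $(Wd,p_0)=1$. By the trivial bound $\Delta(Wd)\ll x/d$, the Cauchy–Schwarz inequality and (BV), the total error is
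$$\ll(\log x)^{O(1)}\Big(x\sum_{d\le x}\frac{16^{M\omega(d)}}d\Big)^{1/2}\Big(x\,e^{-c_1\sqrt{\log x}}\Big)^{1/2}\ll x\,e^{-\frac{c_1}3\sqrt{\log x}} .$$
Dividing by $|I|\sim x/(4W)$, we get
$$\langle\chi_h\Phi^2\rangle=\frac{1+o(1)}{\rho\log x}\,\mathbb E^*_{\{h\}}\Phi_{\{h\}}^2+O\big(e^{-\frac{c_1}4\sqrt{\log x}}\big).$$
Sum over $h\in\mathcal H_1$, using Lemma 3 and $|\mathcal H_1|\ge\rho H/2$. This gives
$$\langle N_1\Phi^2\rangle\ge0.4\lambda\gamma^2V\ge(3m+2)V.\tag{7}$$

**Step 2: primes in the first interval are suppressed.** For $h\in\mathcal H_0$ and $l\in\mathcal H_1$,
$$\chi_h\chi_l\Phi^2\le v_0(S_h)^2\,v_0(S_l)^2\,\Phi_{\{h,l\}}^2 .$$
Since $\gamma_{\{h,l\}}=0$, (4) gives $\mathbb E\Phi_{\{h,l\}}^2\le16\gamma^4\delta V$. By Lemmas 3 and 4, independence and (3),
$$\langle N_0N_1\Phi^2\rangle\le2(k\,\mathbb Ev_0^2)^2\cdot16\gamma^4\delta V+o(1)\le32\Lambda^2\delta V+o(1)\le V.\tag{8}$$

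**Step 3: positivity.** Lemmas 2–4 give $\langle\Phi^2\rangle\le3V$. Together with (7) and (8), this yields
$$\big\langle(N_1-m-N_0N_1)\,\Phi^2\big\rangle\ge V\ge1 .$$
Let $\mathcal G$ be the set of $t\in I$ with $N_0=0$ and $N_1>m$. Then $N_1-m-N_0N_1\le N_1\mathbf 1_{\mathcal G}$. By Hölder's inequality,
$$1\le\langle\Phi^4\rangle^{1/2}\,\langle N_1^4\rangle^{1/4}\,\big(|\mathcal G|/|I|\big)^{1/4}.$$

Lemmas 2–4 give $\langle\Phi^4\rangle\ll1$. Since $\chi_h\le v_0(S_h)^2$, Lemmas 3 and 4 also give
$$\langle N_1^4\rangle\le2\,\mathbb E\Big(\sum_hv_0(S_h)^2\Big)^4+o(1)\le30\Lambda^4+o(1).$$
For the last bound, group the terms by the 15 partitions of four indices and apply (3) with $j=0$.

Therefore $|\mathcal G|\gg|I|$. Summing over $b$ modulo $W$ proves the proposition. ∎

### Completion of the proof

Proposition 6 contains the case $m=0$, so let $m\ge1$. We have
$$N(n+1)-N(n)=\mathbf 1_{\mathbb P}(n+H+1)-\mathbf 1_{\mathbb P}(n+1).\tag{9}$$

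For each $n$ in Proposition 6, let $n'$ be the least integer in $(n,n+H]$ with $N(n')\ge m$. By (9), $N(n')=m$ and $p=n'+H$ is prime. Each such $p$ arises from at most $H$ values of $n$. Hence, for some $c_2=c_2(\lambda,m)>0$, there are at least $c_2x/H$ primes $p\in(x/4+H,x]$ with $N(p-H)=m$.

Fix a small $\varepsilon\in(0,\frac12)$, and put $L=\lfloor\varepsilon H\rfloor$. Discard $p$ if there is a prime in $(p,p+L]$ or in $(p-H,p-H+L]$. The function $d/\varphi(d)$ has a finite mean value. So by (U), for large $x$ the number of discarded primes is
$$\ll\frac x{(\log x)^2}\Big(\sum_{d\le L}+\sum_{H-L\le d<H}\Big)\frac d{\varphi(d)}\ll\frac{\varepsilon x}H,$$
with implied constants independent of $\varepsilon$. Choose $\varepsilon$ so that at least $c_2x/(2H)$ primes remain.

For each remaining $p$, (9) shows that $N(p-H+s)=m$ for all $0\le s\le L$. The remaining primes are more than $L$ apart, so these blocks of $L+1$ integers are disjoint. They lie in $(x/4,x]$ and contain at least $c_2\varepsilon x/2$ integers in total. This proves the first assertion.

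Finally, for $x/4<n\le x$ we have $\lambda\log x-\lambda\log n=O(1)$. So replacing $\lambda\log x$ by $\lambda\log n$ changes the prime count for only $O(x/\log x)$ of these $n$. This proves the second assertion. ∎
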